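\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dist}{dist}

\title{Gaussian fluctuations for the number of lattice points\\ in a three-dimensional ball}
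\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the error term in the count of integer points in the ball of radius $R$ centered at the origin of $\R^3$. Its mean square has been known since Jarn\'ik. We prove that, once divided by $R\sqrt{\log R}$, it converges in distribution to a Gaussian variable. The main ingredient is a sharp form, with no factor $N^\epsilon$, of the Robert--Sargos bound for the almost solutions of $n_1^\alpha+n_2^\alpha=n_3^\alpha+n_4^\alpha$. We also show that the error term takes values of both signs as large as $R\exp(c\sqrt{\log R}/\log\log R)$, which improves on the lower bounds of Szeg\H{o} and Tsang.
\end{abstract}

\begin{description}
\item{\textbf{Keywords:}} Central Limit Theorem, Flat torus, Lattice points, Sphere problem, Weyl Law.
\item{\textbf{Mathematics Subject Classification 2020:}} 11P21, 11D75, 35P20, 60F05.
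\end{description}

\tableofcontents

\section{Introduction}

\subsection{Background}

For $R>0$, let $\cN(R)$ be the number of points of $\Z^3$ with norm at most $R$. This is also the number of Laplace eigenvalues of the torus $\R^3/\Z^3$ that do not exceed $4\pi^2R^2$. The sphere problem asks for the behavior of
\begin{equation*}
F(R)=\frac1R\left(\cN(R)-\frac43\pi R^3\right),
\end{equation*}
the normalized remainder in the Weyl Law on this torus. We are interested in the distribution of $F(R)$ for a large random radius.

In dimension $2$, the corresponding question was answered by Heath-Brown~\cite{HB}. The normalized error term is almost periodic in mean square and has a limit law, which is not Gaussian (see also~\cite{BCDL}). Almost periodicity also governs dimensions $4$ and higher~\cite{Pet}, and balls of $\R^3$ with a Diophantine center~\cite{BB}. It fails for $F$, whose mean square is unbounded. The following result is due to Jarn\'ik~\cite{Jar}; the constant is written as in Bleher--Dyson~\cite{BD}.

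\begin{thm}[Jarn\'ik]\label{thm Jarnik}
Let $\kappa=\dfrac{32\,\zeta(2)}{7\,\zeta(3)}$. As $T\to+\infty$, we have $\displaystyle\frac1T\int_1^TF(R)^2\dd R\sim\kappa\log T$.
\end{thm}

Lower order terms were obtained later~\cite{Lau,HKLW}. These works leave open whether $F(R)/\sqrt{\log R}$ has a limit law. A Gaussian is the expected answer, and we claim no credit for this prediction. As far as we know, even the existence of a limit had not been proved. The closest result is the Central Limit Theorem of Hughes and Rudnick~\cite{HR} for planar annuli whose width decays more slowly than any power of the radius. It is proved by computing all moments, which requires the relevant frequencies to be of size $R^{o(1)}$. The variance of $F$, on the contrary, is spread over all frequencies between $1$ and $R$. Recent work on three-dimensional tori~\cite{KMW} concerns the pair correlation of Diophantine boxes, at the scale of the mean spacing.

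Our problem has a parallel in the work of Letendre and Uebersch\"ar~\cite{LU}, who studied eigenfunctions of point scatterers on flat $2$-tori. They express moments as counts of additive relations between frequencies. They then make the frequencies generic, so that the only remaining relations are those where terms cancel in pairs. The moments are then generated by a product of Bessel functions, and they become Gaussian exactly when the multiplicities of the Laplace eigenvalues diverge. A similar mechanism is at work for $F$. The multiplicity $r_3(n)=\card\{v\in\Z^3\mid |v|^2=n\}$ has average order $\sqrt n$, and this growth is what prevents a few frequencies from carrying the variance. The difficulty is that our frequencies are given and cannot be randomized. In this paper we show that they are generic enough, and we deduce that the limit law exists and is Gaussian.

\subsection{Method and main results}

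We write $e(t)=e^{2i\pi t}$, and $f\ll g$ means $f=O(g)$. Let $w$ be a smooth probability density with compact support in $(0,+\infty)$. For large $T$, we set $\E[f]=\int f(Tu)w(u)\dd u$. The proof has three steps.

\paragraph{Step 1: approximation by trigonometric sums.}
We describe the low frequencies of $F$ by Poisson summation, and the high frequencies by the circle method.

\begin{dfn}\label{def admissible}
Let $\delta\in(0,\frac1{10})$, let $M$ be a positive integer, and let $I_T=\Z\cap[T^\delta,T^{\frac23-\delta}]$. An \emph{admissible sum} is a family of functions, indexed by $T$, of the form
\begin{equation*}
S(R)=\Re\sum_{n\in I_T}a_n\,e(\sqrt n\,R)+\Re\sum_{n\in I_T}b_n\,e\!\left(\frac{MR^2}{n}\right),
\end{equation*}
where $|a_n|+|b_n|\ll n^{-\frac12}$ uniformly in $T$. We set $v(S)=\frac12\sum_{n\in I_T}(|a_n|^2+|b_n|^2)$.
\end{dfn}

\begin{prop}\label{prop approximation}
For every $\epsilon>0$, there exist an admissible sum $S$ and $\kappa'\in[\kappa-\epsilon,\kappa]$ such that $v(S)\sim\kappa'\log T$ and $\E[(F-S)^2]=(\kappa-\kappa'+o(1))\log T$.
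\end{prop}

\paragraph{Step 2: additive relations between frequencies.}
The fourth moment of $S$ is governed by the following sets, with $\alpha=\frac12$ and $\alpha=-1$.

\begin{dfn}
For $N\geq1$ and $\xi\geq0$, let $\cE_\alpha(N,\xi)$ be the set of $n\in\Z^4\cap[N,4N]^4$ such that
\begin{equation*}
|n_1^\alpha+n_2^\alpha-n_3^\alpha-n_4^\alpha|\leq\xi N^\alpha .
\end{equation*}
We call $n\in\Z^4$ \emph{paired} if $\{n_1,n_2\}=\{n_3,n_4\}$.
\end{dfn}

\begin{thm}\label{thm counting}
Let $\alpha\in\mathbb{Q}\setminus\{0,1,2\}$.
\begin{enumerate}
\item\label{count 1} We have $\card\cE_\alpha(N,\xi)\ll N^2+\xi N^4$, with a constant depending only on $\alpha$.
\item\label{count 2} There exists $c>0$ with the following property. For every $\epsilon>0$ there is $\vartheta>0$ such that, for $N$ large enough, at most $\epsilon N^2$ unpaired elements of $\cE_\alpha(N,cN^{-2})$ satisfy $|n_1-n_3|\leq\vartheta N$.
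\end{enumerate}
\end{thm}

\begin{rem}
Robert and Sargos~\cite{RS} proved the first point with an extra factor $N^\epsilon$, for all real $\alpha\neq0,1$. Some loss is unavoidable for $\alpha=2$, where the number of exact solutions is of order $N^2\log N$.
\end{rem}

\paragraph{Step 3: independence of scales.}
If the phases in $S$ were independent and uniform, its characteristic function would be the product of Bessel functions $\prod_nJ_0(t|a_n|)J_0(t|b_n|)$, as in~\cite{LU}. We show that the true sum has the same Gaussian limit as this model.

\begin{prop}\label{prop CLT}
Let $S$ be an admissible sum and let $t\in\R$. As $T\to+\infty$, we have
\begin{equation*}
\E\left[\exp\left(\frac{itS}{\sqrt{\log T}}\right)\right]=\exp\left(-\frac{t^2v(S)}{2\log T}\right)+o(1).
\end{equation*}
\end{prop}

These three steps give our main theorem.

\begin{thm}\label{thm main}
Let $R$ be uniformly distributed in $[2,T]$. As $T\to+\infty$, the random variable
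\begin{equation*}
\frac{\cN(R)-\frac43\pi R^3}{R\sqrt{\kappa\log R}}
\end{equation*}
converges in distribution to a standard real Gaussian.
\end{thm}

\begin{rem}
The proof gives the same limit for $F(R)/\sqrt{\kappa\log T}$ when $R/T$ has any fixed probability density on $(0,+\infty)$. In particular, one may choose the energy $R^2$ uniformly.
\end{rem}

Our last result concerns extreme values. To our knowledge, the best lower bounds so far are $F(R)=\Omega_-(\sqrt{\log R})$, due to Szeg\H{o}~\cite{Sze}, and $F(R)=\Omega_+(\sqrt{\log R})$, due to Tsang~\cite{Tsa}. Thm.~\ref{thm main} already shows that neither is sharp. Much larger values occur at special radii, where the phases are far from independent.

\begin{thm}\label{thm omega}
For every $c<2$, the function $F(R)\exp\left(-c\,\dfrac{\sqrt{\log R}}{\log\log R}\right)$ is unbounded above and unbounded below as $R\to+\infty$. In particular, $F(R)$ is not bounded by any power of $\log R$.
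\end{thm}

\subsection{Discussion of the method}

The exponent $\frac23$ in Def.~\ref{def admissible} is forced. For either type of sum, the terms with $n$ of size $N$ have a bounded fourth moment as long as $N\leq T^{\frac23-\delta}$. In the variable $R$, the first type oscillates at frequency $\sqrt n\leq T^{\frac13}$, and the second at frequency about $T/n\geq T^{\frac13}$. Thus the two types together cover all scales, apart from a proportion $O(\delta)$.

We never compute a moment of order larger than $4$. Relations between distant scales are excluded by their sizes, as in the work of Salem and Zygmund on lacunary series~\cite{SZ}, and we use Bernstein's classical device of long blocks separated by short gaps. There are only about $\log T$ scales, so a loss of $N^\epsilon$ in the fourth moment would be fatal. So would the loss $\exp(c\sqrt{\log N})$ in Huang's general theorem on rational points near surfaces~\cite{Hua}. This is why we need Thm.~\ref{thm counting}.

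The proof of Thm.~\ref{thm counting} borrows several ideas. Like~\cite{RS} and~\cite{Hua}, it runs an induction on a surface and its dual at the same time. It sorts degenerate lattices by the rank of a dense sublattice, as Eskin, Margulis and Mozes do for quadratic forms~\cite{EMM98,EMM05}, and rank two is again the critical case. There we use the slow growth of polynomials, in the spirit of~\cite{KM}. A line that stays close to the surface stays fairly close on a much longer interval, and so it carries a larger share of the points at a smaller scale. For Thm.~\ref{thm omega} we average over an arithmetic progression. This method goes back to Erd\H{o}s and Shapiro~\cite{ES}, and Adhikari and P\'etermann~\cite{AP} applied it to lattice point problems.

We obtain no rate of convergence in Thm.~\ref{thm main}, and we do not prove that the moments of order larger than $2$ converge.

\subsection{Organization of the paper}

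Sect.~\ref{sec approximation} contains the proof of Prop.~\ref{prop approximation}. Sect.~\ref{sec counting} proves Thm.~\ref{thm counting} and can be read on its own. We combine the two in Sect.~\ref{sec limit}, where we prove Prop.~\ref{prop CLT} and Thm.~\ref{thm main}. Thm.~\ref{thm omega} is proved in Sect.~\ref{sec omega}. App.~\ref{sec reminder} recalls some geometry of numbers, and App.~\ref{sec technical} contains two elementary lemmas.

\section{Approximation of the error term by trigonometric sums}
\label{sec approximation}

In this section we construct a sum $S$ that is nearly an orthogonal projection of $F$. Thm.~\ref{thm Jarnik} then shows that little variance is left over.

\subsection{Oscillatory integrals}
\label{subsec oscillatory}

Fix $0<c_1<c_2$ such that $w$ is supported in $[c_1,c_2]$, and set $\|f\|^2=\frac1T\int_{c_1T}^{c_2T}|f|^2$. A quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$. The terms of an admissible sum have the form $e(n^\alpha\varphi(R))$, where $(\alpha,\varphi)$ is one of the two \emph{types} $(\frac12,R)$ and $(-1,MR^2)$. We set $\Phi=\varphi(T)$.

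If $\omega$ is smooth with compact support in $(0,+\infty)$, then for every $k$,
\begin{equation}\label{eq nonstationary}
\frac1T\int\omega(R/T)\,e(\nu\varphi(R))\dd R\ll(1+|\nu|\Phi)^{-k}.
\end{equation}
For $n,m\in I_T$, the numbers $n^\alpha\pm m^\alpha$ either vanish or are $\gg T^{\frac23}/\Phi$ in absolute value. Hence any sum $Y=\sum_{n\in I_T}c_ne(n^\alpha\varphi)$ satisfies
\begin{equation}\label{eq orthogonality}
\|Y\|^2\ll\sum|c_n|^2,\qquad \E[(\Re Y)^2]=\left(\tfrac12+o(1)\right)\sum|c_n|^2 .
\end{equation}

\begin{lem}\label{lem parts}
Let $Z=\sum_{\nu\neq0}c_\nu e(\nu\varphi)$ be a finite sum, and let $Z^\flat=\sum_\nu\frac{Tc_\nu}{\Phi\nu}e(\nu\varphi)$. For every $\mathcal C^1$ function $f$, we have $\E[fZ]\ll\|Z^\flat\|\left(\|f'\|+T^{-1}\|f\|\right)$.
\end{lem}

\begin{proof}
We have $2i\pi Z=\frac{\Phi}{T\varphi'}(Z^\flat)'$, and $\frac{\Phi}{T\varphi'}$ equals $1$ or $\frac T{2R}$. Integrate by parts and apply the Cauchy--Schwarz inequality.
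\end{proof}

We also use the following consequence of Poisson summation. Fix $\epsilon>0$ and a smooth compactly supported function $\omega$ on $\R^3$. If $q\leq T^{1-\epsilon}$, and $\chi$ is a function on $(\Z/q\Z)^3$ bounded by $1$, with mean $\langle\chi\rangle$, then
\begin{equation}\label{eq Poisson}
\sum_{v\in\Z^3}\chi(v)\,\omega(v/T)-\langle\chi\rangle\int_{\R^3}\omega(v/T)\dd v\quad\text{is negligible.}
\end{equation}

\subsection{Fourier coefficients of the error term}

For coprime $a$ and $q$, let $G(a,q)=q^{-3}\sum_{v\in(\Z/q\Z)^3}e(a|v|^2/q)$. By the classical evaluation of Gauss sums, $|G(a,q)|^2=g(q)q^{-3}$, where $g(q)$ equals $1$ if $q$ is odd, $0$ if $q\equiv2\pmod4$, and $8$ if $4\mid q$. We also use the local density
\begin{equation*}
\rho_M(n)=M^{-2}\card\{v\in(\Z/M\Z)^3\mid |v|^2\equiv n\}.
\end{equation*}

\begin{lem}\label{lem coefficients}
\begin{enumerate}
\item For $n\in I_T$, the quantity $\E[F(R)\cos(2\pi\sqrt nR)]+\dfrac{r_3(n)}{2\pi n}$ is negligible.
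\item For $a\geq1$ and $q\leq T^{\frac23}$ coprime, $\E[F(R)e(-aR^2/q)]=\dfrac q{ia}G(-a,q)+O(q/T)$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $f(v)=\E[R^{-1}\cos(2\pi\sqrt nR)\mathbf 1_{|v|\leq R}]$ is smooth with compact support. By Poisson summation, the first expectation equals $\sum_{k\in\Z^3\setminus\{0\}}\hat f(k)$, where
\begin{equation*}
\hat f(k)=\E\left[\cos(2\pi\sqrt nR)\left(-\frac{\cos(2\pi|k|R)}{\pi|k|^2}+\frac{\sin(2\pi|k|R)}{2\pi^2|k|^3R}\right)\right].
\end{equation*}
If $|k|^2\neq n$, then $\bigl||k|-\sqrt n\bigr|\gg T^{-\frac13}$, and by Eq.~\eqref{eq nonstationary} these terms have a negligible sum. Each of the other terms equals $-\frac1{2\pi n}$, up to a negligible error.

For the second point, let $\nu=a/q$, $P(x)=\sqrt xF(\sqrt x)$ and $h(x)=w(\sqrt x/T)/(2Tx)$. The expectation equals
\begin{equation*}
\int P(x)h(x)e(-\nu x)\dd x=\frac1{2i\pi\nu}\left(\int h(x)e(-\nu x)\dd P(x)+\int P(x)h'(x)e(-\nu x)\dd x\right).
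\end{equation*}
The last integral is $O(1/T)$, by the trivial bound $P(x)\ll x$. The first one is
\begin{equation*}
\sum_{v\in\Z^3}h(|v|^2)e(-\nu|v|^2)-2\pi\int\sqrt x\,h(x)e(-\nu x)\dd x .
\end{equation*}
Here the integral is negligible. Since $\int_{\R^3}h(|v|^2)\dd v=2\pi$, Eq.~\eqref{eq Poisson} shows that the sum is $2\pi G(-a,q)$, up to a negligible error.
\end{proof}

\subsection{Proof of Prop.~\ref{prop approximation}}

Let $A$ be a large integer and $M=A!$. We set $S=V+U$, where
\begin{equation*}
V(R)=-2\sum_{n\in I_T}\frac{\rho_M(n)}{\sqrt n}\cos(2\pi\sqrt nR),\qquad
U(R)=\Re\sum_{a=1}^A\ \sum_{\substack{(q,a)=1\\ Mq/a\in I_T}}\frac{2q}{ia}G(-a,q)\,e\!\left(\frac{aR^2}q\right).
\end{equation*}
Distinct pairs $(a,q)$ give distinct integers $n=Mq/a$, and $a/q=M/n$. Hence $S$ is admissible. Let $\mathcal L=(\frac23-2\delta)\log T$, so that $\sum_{n\in I_T}1/n\sim\mathcal L$.

Let $m_A$ be the mean value of the periodic function $\rho_M^2$. By Eq.~\eqref{eq orthogonality}, $\E[V^2]\sim v(V)\sim2m_A\mathcal L$. Counting lattice points in residue classes, the sum of $r_3(n)$ over $n\leq x$ with $n\equiv b\pmod M$ is $\left(\frac43\pi\rho_M(b)M^{-1}+o(1)\right)x^{\frac32}$. By Lem.~\ref{lem coefficients} and partial summation,
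\begin{equation*}
\E[FV]=\sum_{n\in I_T}\frac{\rho_M(n)r_3(n)}{\pi n^{\frac32}}+o(1)\sim2m_A\mathcal L .
\end{equation*}
By Parseval's identity on $\Z/M\Z$, we have $m_A=\sum_{q\mid M}\phi(q)g(q)q^{-3}$, where $\phi$ is Euler's function. As $A\to+\infty$, this increases to
\begin{equation*}
\frac43\prod_{p>2}\frac{1-p^{-3}}{1-p^{-2}}=\frac{8\zeta(2)}{7\zeta(3)}=\frac\kappa4 .
\end{equation*}

Similarly, Eq.~\eqref{eq orthogonality} and Lem.~\ref{lem coefficients} give $\E[U^2]\sim v(U)$ and $\E[FU]=v(U)+O(1)$. The mean value of $q\mapsto g(q)\mathbf 1_{(q,a)=1}$ is $\frac52\phi(a)/a$ for odd $a$, and $\phi(a)/a$ for even $a$. Thus
\begin{equation*}
v(U)=2\sum_{a=1}^A\frac1{a^2}\sum_{\substack{(q,a)=1\\ Mq/a\in I_T}}\frac{g(q)}q\sim\kappa_A\mathcal L,
\qquad\text{where }\ \kappa_A=5\sum_{\substack{a\leq A\\ a\text{ odd}}}\frac{\phi(a)}{a^3}+2\sum_{\substack{a\leq A\\ a\text{ even}}}\frac{\phi(a)}{a^3}.
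\end{equation*}
The series $\sum\phi(a)a^{-3}$ has sum $\zeta(2)/\zeta(3)$, and its odd terms account for $\frac67$ of this sum. So $\kappa_A$ increases to $\kappa$.

Next, $\|V'\|\ll T^{\frac13}\sqrt{\log T}$ and $\|U^\flat\|\ll T^{-\frac13-\delta}\sqrt{\log T}$, so $\E[UV]=o(1)$ by Lem.~\ref{lem parts}. Finally, $\E[F^2]\sim\kappa\log T$, by Thm.~\ref{thm Jarnik} and an integration by parts. Expanding the square, we get the result with $\kappa'=(2m_A+\kappa_A)(\frac23-2\delta)$. This number is at most $\kappa$, and it tends to $\kappa$ as $A\to+\infty$ and $\delta\to0$. \qed

\section{Additive relations between frequencies}
\label{sec counting}

Here we prove Thm.~\ref{thm counting}. We divide a neighborhood of the cone of exact solutions into $O(N^2)$ convex cells of volume about $1$. A cell can contain many integer points only if $\Z^4$ has a dense sublattice there. We bound the contribution of such cells by a small multiple of the same count at smaller scales.

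In this section, implied constants depend only on $\alpha$ unless a subscript says otherwise, and $N$ is large in terms of all the other parameters. We write $\hat v=v/|v|$.

\subsection{Cells and successive minima}

Let $s=(1,1,-1,-1)$ and $\psi(x)=\sum_is_ix_i^\alpha$, for $x\in(0,+\infty)^4$. Let $\Sigma$ be the cone $\psi^{-1}(0)$. We set
\begin{equation*}
\cC(\tau)=\left\{x\in(0,+\infty)^4\ \middle|\ \forall i,j,\ x_i^\alpha\leq e^\tau x_j^\alpha\right\},\qquad \tau_0=|\alpha|\log4,\qquad \tau(N)=\tau_0+N^{-\frac1{10}} .
\end{equation*}
All the geometry takes place in $\cC(\tau_0+2)$, where $\dist(v,\Sigma)\asymp|v|\,|\psi(\hat v)|$. We will count
\begin{equation*}
\cP_\alpha(N)=\left\{n\in\Z^4\cap\cC(\tau(N))\ \middle|\ N\leq|n|\leq2N,\ \dist(n,\Sigma)\leq1/N\right\}.
\end{equation*}
The slow decay of $\tau(N)$ makes room for the induction. For every constant $C$ and $N$ large enough,
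\begin{equation}\label{eq room}
\tau(N)+CN^{-\frac15}\leq\tau(N')\qquad\text{whenever }1\leq N'\leq N/2 .
\end{equation}

Let $\beta=\alpha/(\alpha-1)$, which is also in $\mathbb{Q}\setminus\{0,1,2\}$. Every object above has a twin with $\beta$ in place of $\alpha$ and the same $\tau_0$. For a unit vector $x\in\Sigma$, let $y=y(x)$ be the unit normal proportional to $(s_ix_i^{\alpha-1})_i$. Since $|y_i|^\beta$ is proportional to $x_i^\alpha$, the vector $(s_iy_i)_i$ lies on the twin cone. It belongs to the twin of $\cC(\tau)$ exactly when $x\in\cC(\tau)$, and the normal there gives back $x$, up to the same signs. So $x\mapsto y$ is a diffeomorphism. Hence $|y(x)-y(x')|\asymp|x-x'|$, and the function $x'\mapsto y(x')\cdot x$ has a non-degenerate critical point at $x$, with value $0$.

Let $v^\top$ be the component of $v\in\R^4$ orthogonal to $x$ and $y$. We define two Euclidean norms, dual to each other:
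\begin{align*}
\|v\|_{x,N}^2&=N^{-2}(v\cdot x)^2+|v^\top|^2+N^2(v\cdot y)^2,\\
(\|v\|^*_{x,N})^2&=N^{-2}(v\cdot y)^2+|v^\top|^2+N^2(v\cdot x)^2 .
\end{align*}
The lattice $\Z^4$ has covolume $1$ for both. Up to the signs $s_i$, the second norm is the twin of the first. If $|x-x'|\ll1/N$, then $|y(x')\cdot x|\ll N^{-2}$, and it follows that $\|\cdot\|_{x,N}\asymp\|\cdot\|_{x',N}$. By Taylor's formula at $x$, if $v\cdot x>0$, $\|v\|_{x,N}\leq t$ and $|v|/t$ is large enough, then
\begin{equation}\label{eq Taylor}
\dist(v,\Sigma)\ll\frac tN+\frac{t^2}{|v|}.
\end{equation}

For $n\in\cP_\alpha(N)$, let $x(n)$ be the direction of the point of $\Sigma$ closest to $n$. Then $|x(n)-\hat n|\ll N^{-2}$ and $\|n\|_{x(n),N}\asymp1$. Choose a maximal $\frac1N$-separated subset of the points $x(n)$, and call its elements \emph{centers}. There are $O(N^2)$ of them. Assign each $n$ to a center within distance $1/N$ of $x(n)$. The points assigned to a center $x$ form its \emph{cell}. They satisfy $\|n\|_{x,N}\leq C_1$ for some constant $C_1\geq1$.

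Let $\mu_1\leq\dots\leq\mu_4$ be the successive minima of $\Z^4$ for $\|\cdot\|_{x,N}$, and let $\mu_1^*$ be the first minimum for the dual norm. The \emph{density} of the cell is $\lambda=\prod_i\max(1,\mu_i^{-1})$. The cell has $O(\lambda)$ points (see App.~\ref{sec reminder}). Finally, let
\begin{equation*}
D(N)=1+\max_{\gamma\in\{\alpha,\beta\}}\ \sup_{1\leq N'\leq N/2}\frac{\card\cP_\gamma(N')}{N'^2}.
\end{equation*}

\begin{prop}\label{prop rich}
For every $\epsilon>0$ there exists $\lambda_0$ such that, for $N$ large enough, the cells of density larger than $\lambda_0$ contain at most $\epsilon D(N)N^2$ unpaired points in total.
\end{prop}

The proof takes up the next three subsections.

\subsection{Short vectors}

\begin{lem}\label{lem short}
If $K_0$ is large enough, the sum of $1/\mu_1$ over all centers with $1/\mu_1\geq K_0$ is $O(K_0^{-1}D(N)N^2)$. The same holds with $\mu_1^*$ in place of $\mu_1$.
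\end{lem}

\begin{proof}
Let $x$ be such a center and $v$ a shortest vector, with $v\cdot x\geq0$. Let $K$ and $H$ be the powers of $2$ such that $K\leq1/\mu_1<2K$ and $H\leq|v|<2H$. Then $KH\leq N$ and $|\hat v-x|\ll(KH)^{-1}$. By Eq.~\eqref{eq Taylor}, $\dist(v,\Sigma)\ll K^{-2}H^{-1}$. If $KH\geq N^{\frac15}$, Eq.~\eqref{eq room} then shows that $v\in\cP_\alpha(H)$, with $H\leq N/2$.

Now fix $v$ and $K$, and let us count the corresponding centers. The discs of radius $\frac1{2N}$ around them are disjoint. Every point $x'$ of these discs satisfies $\|v\|_{x',N}\ll1/K$, hence
\begin{equation*}
|x'-\hat v|\ll(KH)^{-1}\qquad\text{and}\qquad|y(x')\cdot\hat v|\ll(KHN)^{-1}.
\end{equation*}
The first condition confines $x'$ to a small disc. On this disc, in suitable local coordinates, one second derivative of $x'\mapsto y(x')\cdot\hat v$ is $\gg1$ in absolute value. If $|f''|\gg1$ on an interval, then $\{|f|\leq t\}$ has measure $O(\sqrt t)$. So the two conditions define a set of area $O((KH)^{-1}(KHN)^{-\frac12})$, and there are $O((N/KH)^{\frac32})$ centers.

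For given $H$, there are at most $D(N)H^2$ vectors $v$ if $KH\geq N^{\frac15}$, and $O(H^4)$ in any case. Summing over powers of $2$ with $K\geq K_0/2$, we obtain the bound
\begin{equation*}
\sum_{KH\leq N}\frac{D(N)N^2}K\left(\frac{KH}N\right)^{\frac12}+\sum_{KH\leq N^{1/5}}N^{\frac32}K^{-\frac12}H^{\frac52}\ll\frac{D(N)N^2}{K_0}.
\end{equation*}
For $\mu_1^*$, apply the same argument to the twin cone, on which the points $(s_iy_i(x))_i$ are separated by $\gg1/N$.
\end{proof}

\subsection{Dense planes}

We use three parameters, chosen in this order: $L$ large, $\theta$ small and $\lambda_0$ large. A cell is \emph{planar} if $\lambda>\lambda_0$, $\mu_2\leq\theta$ and $\mu_3>C_1$.

\begin{lem}\label{lem planes}
If $L$ is large enough, $\theta$ is small in terms of $L$, and $\lambda_0$ is large in terms of $L$, then the planar cells contain $O(L^{-1}D(N)N^2)$ unpaired points. The implied constant does not depend on $L$, $\theta$ or $\lambda_0$.
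\end{lem}

\begin{proof}
In a planar cell, two vectors $v_1,v_2$ realizing $\mu_1,\mu_2$ form a basis of a primitive lattice $W\subset\Z^4$ of rank $2$. Since $\mu_3>C_1$, the whole cell lies in $W$. We write $W_\R$ for the span of $W$ and $\Delta$ for its covolume in the usual metric.

\medskip
\noindent\emph{(a) The arc attached to $W$.}
Consider the unit vectors $p\in W_\R\cap\cC(\tau_0+2)$ such that $|\psi(p)|\leq C_2N^{-2}$, where $C_2$ is a large constant. As $\alpha$ is rational, these sets form a semi-algebraic family, so each is a union of $O(1)$ arcs~\cite{BCR}. Let $n$ be a point of a planar cell with center $x$ and lattice $W$. If $v\in W_\R$ and $\|v\|_{x,N}\leq\frac12$, then by Eq.~\eqref{eq Taylor} the direction of $n+v$ lies in the same arc as $\hat n$.

Among the arcs obtained in this way from a given $W$, choose a longest one. Let $\ell$ be its length, $n_0$ a point from which it arises, and $x$, $v_1$, $v_2$, $\lambda$, $\mu_i$ the data of the cell of $n_0$. The sector of radius $3N$ over each of our arcs is convex and contains three non-collinear points of $W$. Hence
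\begin{equation}\label{eq upper}
\text{the planar cells with lattice $W$ contain }O(N^2\ell/\Delta)\text{ points.}
\end{equation}
Let $v^\perp$ be the component of $v\in W_\R$ orthogonal to $n_0$. From the above and the definition of the norm,
\begin{equation}\label{eq shape}
|v|\leq N\|v\|_{x,N},\qquad|v^\perp|\ll\min(1,N\ell)\,\|v\|_{x,N}.
\end{equation}
We set $\lambda_W=N\min(1,N\ell)/\Delta$. Applying Eq.~\eqref{eq shape} to $v_1$ and $v_2$ gives $\lambda_W\gg(\mu_1\mu_2)^{-1}=\lambda>\lambda_0$. Moreover, $\mu_4\leq\mu_3\mu_4\asymp\lambda$ and $\mu_1^*\asymp1/\mu_4$. Therefore
\begin{equation}\label{eq dual lower}
\|m\|^*_{x,N}\gg1/\lambda_W\qquad\text{for all }m\in\Z^4\setminus\{0\}.
\end{equation}

\medskip
\noindent\emph{(b) Long arcs.}
Let $a=\hat n_0$, let $b\in W_\R$ be a unit vector orthogonal to $a$, and let $f(\sigma)=\psi(a+\sigma b)$. Put $\ell_*=\min(\ell,N^{-\frac14})$. We have $f\ll N^{-2}$ on an interval of length $\ell_*/2$ with endpoint $0$. On this interval, $f$ differs from its Taylor polynomial of degree $8$ by $O(N^{-\frac94})$. All norms on polynomials of degree at most $8$ are equivalent, so
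\begin{equation}\label{eq derivatives}
f^{(k)}(0)\ll N^{-2}\ell_*^{-k}\qquad\text{for }0\leq k\leq8 .
\end{equation}
If $\ell\geq N^{-\frac14}$, Lem.~\ref{lem lines} applies with $\xi\ll N^{-\frac54}$. It shows that every $n\in W$ with $|n|\leq2N$ is paired, since integers at distance $O(N^{-\frac14})$ are equal. We discard these lattices, and from now on $\ell<N^{-\frac14}$.

\medskip
\noindent\emph{(c) Passing to a smaller scale.}
By Eq.~\eqref{eq derivatives} and Taylor's formula,
\begin{equation}\label{eq extension}
f(\sigma)\ll L^8N^{-2}\quad\text{and}\quad f'(\sigma)\ll_LN^{-2}\ell^{-1}\qquad\text{for }|\sigma|\leq2L\ell .
\end{equation}
Let $N'=N/L^8$. Let $\cS_W$ be the set of primitive vectors $n'\in W$ such that $N'\leq|n'|\leq2N'$ and the angle between $n'$ and $n_0$ is at most $L\ell$. These vectors satisfy $\dist(n',\Sigma)\ll L^{-8}/N'$. Together with Eq.~\eqref{eq room}, this gives $\cS_W\subset\cP_\alpha(N')$.

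Rescale $W_\R$ by $1/N'$ along $a$ and by $1/(N'L\ell)$ along $b$. The region defining $\cS_W$ becomes a region of area $3$, with bounded diameter and perimeter. By Eq.~\eqref{eq shape}, $v_1$ and $v_2$ become vectors of length $O(\theta L^8)$. For $\theta$ small enough, Lem.~\ref{lem primitive} gives
\begin{equation}\label{eq lower}
\card\cS_W\geq N'^2L\ell/\Delta .
\end{equation}
Comparing with Eq.~\eqref{eq upper}, we have gained a factor $L$. It remains to check that the sets $\cS_W$ do not overlap much.

\medskip
\noindent\emph{(d) Overlaps produce short dual vectors.}
Let $n'\in\cS_W$, $x'=x(n')$ and $y'=y(x')$. Since $|x'-\hat n'|\ll N'^{-2}$, Eq.~\eqref{eq extension} gives $|b\cdot y'|\ll_LN^{-2}\ell^{-1}$. Thus $\|b\|_{x',N'}\ll_L1+(N\ell)^{-1}$, while $\|\hat n'\|_{x',N'}\ll_L1/N$. So the covolume of $W$ for $\|\cdot\|_{x',N'}$ is $O_L(1/\lambda_W)$.

Suppose that $n'$ also belongs to $\cS_{W_1}$, with $W_1\neq W$. As $n'$ is primitive, there are bases $(n',u)$ of $W$ and $(n',u_1)$ of $W_1$. The product $n'\wedge u\wedge u_1$ is a non-zero multiple of a primitive integer vector $m$ orthogonal to $W$. In the norm $\|\cdot\|_{x',N'}$, we have
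\begin{equation*}
\|n'\wedge u\wedge u_1\|\leq\frac{\|n'\wedge u\|\,\|n'\wedge u_1\|}{\|n'\|}\qquad\text{and}\qquad\|n'\|\asymp1 .
\end{equation*}
Since $\lambda_{W_1}\gg\lambda_0$, there is a constant $C_L$ such that
\begin{equation}\label{eq collision}
\|m\|^*_{x',N'}\leq\eta,\qquad\text{where }\ \eta=\frac{C_L}{\lambda_0\lambda_W}.
\end{equation}
Let $W^\perp$ be the lattice of integer vectors orthogonal to $W$. We call $n'\in\cS_W$ \emph{bad} if Eq.~\eqref{eq collision} holds for some primitive $m\in W^\perp$.

\medskip
\noindent\emph{(e) Few points are bad.}
Let $n'$ and $m$ satisfy Eq.~\eqref{eq collision}. Then $|m|\leq N'\eta$ and $\dist(m,\R y')\leq\eta$. Let $x_0=x(n_0)$ and $y_0=y(x_0)$. We have $|y'-y_0|\ll L\ell+N'^{-2}$, so that $\dist(m,\R y_0)\ll_L\eta+|m|\ell$. Also $|m\cdot x_0|\ll|m|N^{-2}$, because $m\cdot n_0=0$. Hence
\begin{equation*}
\|m\|^*_{x,N}\asymp\|m\|^*_{x_0,N}\ll_L\eta+|m|\ell .
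\end{equation*}
For $\lambda_0$ large, comparison with Eq.~\eqref{eq dual lower} gives $H_0\leq|m|\leq N\eta$, where $H_0=c_L/(\ell\lambda_W)$ and $c_L>0$. This has two consequences, again for $\lambda_0$ large. First, $N\ell\geq1$, so that $\lambda_W=N/\Delta$. Second, $\eta/|m|\leq\ell$, so that $m$ makes an angle $O_L(\ell)$ with the line $\R y_0$.

The lattice $W^\perp$ has covolume $\Delta$. So there are $O_L(1+H^2\ell/\Delta)$ possible vectors $m$ with $H\leq|m|<2H$. Given $m$, the normal $y'$ lies within an angle $O(\eta/H)$ of $\R m$. This confines $x'$, and hence $\hat n'$, to a set of diameter $O(\eta/H)$, since $N'^{-2}\leq\eta/H$. Thus $m$ accounts for $O(1+N^2\eta/(H\Delta))$ primitive vectors $n'$.

We sum over the powers of two $H\in[H_0/2,N\eta]$, of which there are $O(N\eta/H_0)$. The number of bad points is
\begin{equation*}
\ll_L\sum_H\left(1+\frac{H^2\ell}\Delta+\frac{N^2\eta}{H\Delta}+\frac{HN^2\eta\ell}{\Delta^2}\right)\ll_L\frac{N^2\ell}\Delta\left(\eta+\eta^2+\eta\lambda_W+\eta^2\lambda_W\right)\ll_L\frac{N^2\ell}{\lambda_0\Delta}.
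\end{equation*}
By Eq.~\eqref{eq lower}, if $\lambda_0$ is large enough, then at least $\frac12N'^2L\ell/\Delta$ points of $\cS_W$ are not bad. These points belong to no other $\cS_{W_1}$. Therefore
\begin{equation*}
\sum_W\frac{\ell}{\Delta}\leq\frac{2\card\cP_\alpha(N')}{LN'^2}\leq\frac{2D(N)}L,
\end{equation*}
and the lemma follows from Eq.~\eqref{eq upper}.
\end{proof}

\subsection{Proof of Thm.~\ref{thm counting}}

\begin{proof}[Proof of Prop.~\ref{prop rich}]
Choose $L$ so that the bound in Lem.~\ref{lem planes} is at most $\frac\epsilon2D(N)N^2$, then fix $\theta$. Consider a cell with $\lambda>\lambda_0$ that is not planar. If $\mu_2>\theta$, then $\lambda\leq\theta^{-3}/\mu_1$ once $\lambda_0>\theta^{-3}$. Otherwise $\mu_3\leq C_1$, and then $\lambda\asymp\prod_i\max(1,\mu_i)\ll\mu_4\asymp1/\mu_1^*$. By Lem.~\ref{lem short}, with $K_0\asymp\theta^3\lambda_0$, these cells contain $O(\theta^{-6}\lambda_0^{-1}D(N)N^2)$ points. This is at most $\frac\epsilon2D(N)N^2$ if $\lambda_0$ is large enough.
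\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm counting}]
There are $O(N^2)$ paired points, and the cells of density at most $\lambda_0$ contain $O(\lambda_0N^2)$ points. Apply Prop.~\ref{prop rich} with $\epsilon=\frac12$, for $\alpha$ and for $\beta$. Since $D$ is finite and non-decreasing, we obtain $D(2N)\leq C+\frac12D(2N)$ with $C$ independent of $N$. Hence $D$ is bounded.

For $c$ small and $N$ large, we have $\cE_\alpha(N,cN^{-2})\subset\cP_\alpha(2N)\cup\cP_\alpha(4N)$. This proves the first point for $\xi\leq cN^{-2}$. For larger $\xi$, cut $\R$ into consecutive intervals of length $cN^{\alpha-2}$, and let $z_k$ be the number of pairs with $n_1^\alpha+n_2^\alpha$ in the $k$-th interval. Then $\sum z_k^2\ll N^2$. By the Cauchy--Schwarz inequality, $\card\cE_\alpha(N,\xi)\ll(1+\xi N^2)\sum z_k^2$.

For the second point, choose $\lambda_0$ so that the cells of larger density contain at most $\frac\epsilon2N^2$ unpaired points. The points with $|n_1-n_3|\leq\vartheta N$ belong to cells whose centers are within $O(\vartheta+1/N)$ of the curve $x_1=x_3$. There are $O(\vartheta N^2+N)$ such cells. Those of density at most $\lambda_0$ contain at most $\frac\epsilon2N^2$ points, if $\vartheta$ is small and $N$ is large.
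\end{proof}

\section{Limit distribution of the error term}
\label{sec limit}

We return to the notation of Sect.~\ref{subsec oscillatory}. We first translate Thm.~\ref{thm counting} into estimates for double sums, then we add the scales one block at a time.

\subsection{Fourth moments}

\begin{lem}\label{lem fourth}
Let $(\alpha,\varphi)$ be one of the two types, let $N_1,N_2\in[T^\delta,T^{\frac23-\delta}]$, and fix a sign $\pm$. Let
\begin{equation*}
Z=\sum_{n\in[N_1,4N_1]}\ \sum_{m\in[N_2,4N_2]}c_{n,m}\,e((n^\alpha\pm m^\alpha)\varphi),\qquad\text{with }|c_{n,m}|\leq(N_1N_2)^{-\frac12}.
\end{equation*}
\begin{enumerate}
\item We have $\|Z\|\ll1$.
\item Let $\vartheta=\vartheta(T)\to0$. Assume that the sign is $-$, that $N_1=N_2=N$, and that $c_{n,m}=0$ unless $0<|n-m|\leq\vartheta N$. Then $\|Z\|=o(1)$, uniformly in $N$ and in the coefficients.
\end{enumerate}
\end{lem}

\begin{proof}
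Let $h=T^{\frac\delta2}/\Phi$. For both types, $N_i^{\alpha-2}\Phi\geq T^\delta$, so $h\leq cN_i^{\alpha-2}$ for large $T$. Bound the sharp cutoff in $\|Z\|^2$ by a smooth one and use Eq.~\eqref{eq nonstationary}. Up to a negligible error, $N_1N_2\|Z\|^2$ is bounded by a constant times the number of solutions of
\begin{equation}\label{eq quadruples}
|(n^\alpha-n'^\alpha)\pm(m^\alpha-m'^\alpha)|\leq h .
\end{equation}
Sort the two differences into consecutive intervals of length $h$. By the Cauchy--Schwarz inequality, the number of solutions is
\begin{equation*}
\ll\left(\card\cE_\alpha(N_1,cN_1^{-2})\,\card\cE_\alpha(N_2,cN_2^{-2})\right)^{\frac12}\ll N_1N_2 .
\end{equation*}

In the second case, Eq.~\eqref{eq quadruples} shows that $(n,m',m,n')\in\cE_\alpha(N,cN^{-2})$, and we have $0<|n-m|\leq\vartheta N$. A paired solution must satisfy $(n,m)=(n',m')$, so there are $O(\vartheta N^2)$ of them. The other solutions number $o(N^2)$, by Thm.~\ref{thm counting}.\ref{count 2}.
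\end{proof}

\subsection{Proof of Prop.~\ref{prop CLT}}

Let $L=(\log T)^{\frac15}$ and $\Gamma=e^{\sqrt L}$. Note that $\Gamma$ grows faster than any power of $\log T$. Cut $I_T$ into consecutive intervals whose lengths on the logarithmic scale are alternately $L$ and $\sqrt L$, the last one being possibly shorter. By Eq.~\eqref{eq orthogonality}, the intervals of the second kind contribute $O(L^{-\frac12}\log T)$ to the mean square and to $v(S)$, so we may delete them.

Each remaining interval gives one \emph{block} of each type. A block has the form $X=\Re Y$, where $Y=\sum c_ne(n^\alpha\varphi)$ and $c_n\ll n^{-\frac12}$. We call $n^\alpha\Phi/T$ the \emph{frequency} of a term. It equals $\sqrt n$ for the first type and $MT/n$ for the second. Order the blocks as $X_1,\dots,X_J$ by increasing frequency, so that $J\ll L^{-1}\log T$. If the frequencies of $X_j$ range from $\lambda_j$ to $\Lambda_j$, and $\Lambda_0=1$, then
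\begin{equation*}
\lambda_j\geq\Gamma^{\frac12}\Lambda_{j-1}\qquad\text{for }1\leq j\leq J .
\end{equation*}
Let $\sigma_j^2=\frac12\sum|c_n|^2\ll L$ be the variance attached to $X_j$. Let $S_j=X_1+\dots+X_j$ and $u=t/\sqrt{\log T}$. The function $f_j=e^{iuS_{j-1}}$ has modulus $1$, and $\|f_j'\|\ll\Lambda_{j-1}$ by Eq.~\eqref{eq orthogonality}. We expand
\begin{equation}\label{eq expansion}
\E[e^{iuS_j}]=\E[f_j]+iu\,\E[f_jX_j]-\frac{u^2}2\E[f_jX_j^2]+O\left(|u|^3\,\E[|X_j|^3]\right),
\end{equation}
and estimate the last three terms, uniformly in $j$.

\medskip
\noindent\emph{First order.}
We have $\|X_j^\flat\|\ll\sqrt L/\lambda_j$. By Lem.~\ref{lem parts}, $\E[f_jX_j]\ll\sqrt L\,\Gamma^{-\frac12}$.

\medskip
\noindent\emph{Second order.}
Let $\vartheta=\Gamma^{-\frac14}$, and write
\begin{equation*}
X_j^2=\tfrac12|Y|^2+\tfrac12\Re(Y^2)=\sigma_j^2+Z_0+Z_1 .
\end{equation*}
Here $Z_0$ collects the terms of $\frac12|Y|^2$ with $0<|n-m|\leq\vartheta\min(n,m)$, and $Z_1$ collects all the other non-constant terms. Split $Z_0$ into $O(L)$ sums according to the dyadic size of $\min(n,m)$. The second point of Lem.~\ref{lem fourth} gives $\|Z_0\|=o(L)$.

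Every term $e(\nu\varphi)$ of $Z_1$ satisfies $|\nu|\Phi/T\gg\vartheta\lambda_j$. Split $Z_1^\flat$ into $O(L^2)$ sums according to the dyadic sizes of $n$ and $m$. The first point of Lem.~\ref{lem fourth} gives $\|Z_1^\flat\|\ll L^2/(\vartheta\lambda_j)$. By Lem.~\ref{lem parts}, $\E[f_jZ_1]\ll L^2\Gamma^{-\frac14}$. Altogether,
\begin{equation*}
\E[f_jX_j^2]=\sigma_j^2\,\E[f_j]+o(L).
\end{equation*}

\medskip
\noindent\emph{Remainder.}
The same dyadic splitting gives $\|X_j^2\|\ll L^2$. Hence $\E[|X_j|^3]\ll L^3$, and $|u|^3L^3=o(L/\log T)$ by the choice of $L$.

\medskip
Eq.~\eqref{eq expansion} now reads
\begin{equation*}
\E[e^{iuS_j}]=\left(1-\tfrac12u^2\sigma_j^2\right)\E[e^{iuS_{j-1}}]+o(L/\log T).
\end{equation*}
We iterate over the $J$ blocks, and the errors add up to $o(1)$. Since $\max_ju^2\sigma_j^2\to0$ and $\sum_ju^2\sigma_j^2$ is bounded, we get $\E[e^{iuS_J}]=\exp(-\frac12u^2\sum_j\sigma_j^2)+o(1)$. This is the claim. \qed

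\subsection{Proof of Thm.~\ref{thm main}}

Let $t\in\R$ and $\epsilon>0$, and take $S$ and $\kappa'$ from Prop.~\ref{prop approximation}. By Prop.~\ref{prop CLT} and the Cauchy--Schwarz inequality,
\begin{equation*}
\limsup_{T\to+\infty}\left|\E\left[\exp\left(\frac{itF}{\sqrt{\log T}}\right)\right]-e^{-\frac12\kappa't^2}\right|\leq|t|\sqrt\epsilon .
\end{equation*}
Letting $\epsilon\to0$, we see that $F/\sqrt{\kappa\log T}$ converges in distribution to a standard Gaussian, for every smooth density $w$ with compact support. Such densities are dense in $L^1$ among all probability densities on $(0,+\infty)$. So the same limit holds for any fixed density of $R/T$, and also for $R$ uniform in $[2,T]$. In the latter case $\log R/\log T\to1$ in probability, which completes the proof. \qed

\section{Large values of the error term}
\label{sec omega}

This section proves Thm.~\ref{thm omega}. We average $F$ over radii whose squares run through a progression with a highly composite modulus. All the divisors of the modulus then contribute with the same sign.

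\begin{proof}[Proof of Thm.~\ref{thm omega}]
Fix $\epsilon\in(0,\frac14)$. Let $z=(1-2\epsilon)\log T$, and let $M$ be the product of the odd primes up to $z$. By the Prime Number Theorem, $M\leq T^{1-\epsilon}$ for large $T$. Let $x_0\in\{0,M/2\}$ and $x_k=x_0+kM$. Let $h(x)=\omega(x/T^2)$, where $\omega\geq0$ is smooth, non-zero and supported in $[1,4]$.

Set $B(u)=u-\lceil u\rceil+\frac12$. By the Euler--Maclaurin formula, uniformly for $t\geq0$,
\begin{equation*}
M\sum_{x_k\geq t}h(x_k)=\int_t^{+\infty}h+Mh(t)B\!\left(\frac{t-x_0}M\right)+O\!\left(\frac{M^2}{T^2}\right).
\end{equation*}
Sum this over $t=|v|^2$, with $v\in\Z^3$ and $|v|\leq2T$. The left side becomes $M\sum_k\cN(\sqrt{x_k})h(x_k)$. By Eq.~\eqref{eq Poisson}, the integrals add up to $\int\frac43\pi x^{\frac32}h(x)\dd x+O(1)$. By Poisson summation in $k$, this equals $M\sum_k\frac43\pi x_k^{3/2}h(x_k)+O(1)$. Applying Eq.~\eqref{eq Poisson} to the second term as well, we obtain
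\begin{equation*}
M\sum_kF(\sqrt{x_k})\sqrt{x_k}\,h(x_k)=2\pi\,\Theta(x_0)\int\sqrt x\,h(x)\dd x+O(T^3),
\end{equation*}
where
\begin{equation*}
\Theta(x_0)=\sum_{b\bmod M}\rho_M(b)\,B\!\left(\frac{b-x_0}M\right).
\end{equation*}
Since $M\sum_k\sqrt{x_k}h(x_k)\sim\int\sqrt x\,h(x)\dd x\asymp T^3$, a weighted average of values of $F$ on $[T,2T]$ equals $(2\pi+o(1))\Theta(x_0)+O(1)$.

Let us compute $\Theta$. Write $\chi_q$ for the Jacobi symbol $(\frac\cdot q)$. For an odd prime $p$ we have $\rho_p(b)=1+\chi_p(-b)/p$, hence $\rho_M(b)=\sum_{q\mid M}\chi_q(-b)/q$. Using $\sum_{j=0}^{d-1}B(\frac{u+j}d)=B(u)$, we get
\begin{equation*}
\Theta(x_0)=\sum_{q\mid M}\frac1q\sum_{b\bmod q}\chi_q(-b)\,B\!\left(\frac{b-x_0}q\right).
\end{equation*}
The term $q=1$ is bounded. For $q>1$, we insert the expansion $B(u)=-\sum_{k\geq1}\frac{\sin(2\pi ku)}{\pi k}$. It is valid for $u\notin\Z$, and integer arguments occur only with $\chi_q(-b)=0$. The sum $\sum_b\chi_q(b)\sin(2\pi kb/q)$ equals $\chi_q(k)\sqrt q$ if $q\equiv3\pmod4$, and $0$ otherwise. When $x_0=M/2$, the $k$-th term carries an extra sign $(-1)^k$, and $\sum_k(-1)^k\chi_q(k)/k=(\chi_q(2)-1)L(1,\chi_q)$. Therefore
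\begin{equation*}
\Theta(0)=\frac1\pi\sum_{\substack{q\mid M\\ q\equiv3\ (4)}}\frac{L(1,\chi_q)}{\sqrt q}+O(1),\qquad
\Theta(M/2)=-\frac2\pi\sum_{\substack{q\mid M\\ q\equiv3\ (8)}}\frac{L(1,\chi_q)}{\sqrt q}+O(1).
\end{equation*}

All these $L$-values are positive. By the Landau--Page theorem~\cite[Chap.~11]{MV}, we have $L(1,\chi)\gg1/\log M$ for all real primitive non-principal characters of conductor at most $M$, with at most one exception. For each divisor $d$ of $M/15$, one of $d$, $3d$, $5d$, $15d$ is congruent to $3$ modulo $8$. It follows that
\begin{equation*}
\sum_{\substack{q\mid M\\ q\equiv3\ (8)}}\frac1{\sqrt q}\gg\prod_{5<p\leq z}\left(1+\frac1{\sqrt p}\right)=\exp\left((2+o(1))\frac{\sqrt z}{\log z}\right).
\end{equation*}
The exceptional character removes at most $1$ from this sum, and the factor $1/\log M$ is absorbed in the $o(1)$. Hence both $\Theta(0)$ and $-\Theta(M/2)$ are at least
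\begin{equation*}
\exp\left(\left(2\sqrt{1-2\epsilon}+o(1)\right)\frac{\sqrt{\log T}}{\log\log T}\right).
\end{equation*}
Choosing $\epsilon$ such that $2\sqrt{1-2\epsilon}>c$ proves the theorem.
\end{proof}

\appendix

\section{Reminder on the geometry of numbers}
\label{sec reminder}

We list the standard facts used in Sect.~\ref{sec counting}; see~\cite{Cas}. Consider a lattice of covolume $1$ in a Euclidean space of dimension $4$, with successive minima $\mu_1\leq\dots\leq\mu_4$.
\begin{itemize}
\item We have $\mu_1\mu_2\mu_3\mu_4\asymp1$ (Minkowski), and the first minimum of the dual lattice satisfies $\mu_1^*\asymp1/\mu_4$ (Mahler).
\item A ball of bounded radius centered at $0$ contains $O(\prod_i\max(1,\mu_i^{-1}))$ lattice points.
\item Two independent vectors realizing $\mu_1$ and $\mu_2$ form a basis of the set of lattice points in their span.
\end{itemize}
If $W\subset\Z^4$ is a primitive sublattice, then $W$ and $W^\perp$ have the same covolume in the usual metric.

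Now consider a planar lattice of covolume $\Delta$. By Pick's formula, a convex set of area $A$ that contains three non-collinear lattice points contains $O(A/\Delta)$ lattice points. In particular, a sector with vertex $0$, radius $H$ and angle $\vartheta$ contains $O(1+H^2\vartheta/\Delta)$ primitive vectors.

\section{Technical lemmas}
\label{sec technical}

\subsection{Lines close to the cone}

The next lemma is the only place where the condition $\alpha\neq2$ matters. We keep the notation of Sect.~\ref{sec counting}.

\begin{lem}\label{lem lines}
Let $a\in\cC(\tau_0+2)$ and $b\in\R^4$ be orthogonal unit vectors, and let $f(\sigma)=\psi(a+\sigma b)$. Assume that $|f^{(k)}(0)|\leq\xi$ for $0\leq k\leq3$, with $\xi$ small enough. Then $\{1,2,3,4\}$ splits into two pairs $\{i,j\}$, each satisfying $s_i=-s_j$ and $|a_i-a_j|+|b_i-b_j|\ll\xi$.
\end{lem}

\begin{proof}
Let $p_i=s_ia_i^\alpha$ and $t_i=b_i/a_i$. Then $|p_i|\asymp1$ and $t_i\ll1$. Since $\sum a_i^2t_i=0$ and $\sum a_i^2t_i^2=1$, we have $\max|t_i-t_j|\gg1$. Moreover,
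\begin{equation*}
f^{(k)}(0)=\alpha(\alpha-1)\cdots(\alpha-k+1)\sum_ip_it_i^k .
\end{equation*}
As $\alpha\notin\{0,1,2\}$, we deduce that $\sum_ip_iQ(t_i)\ll\xi$ for every polynomial $Q$ of degree at most $3$ with bounded coefficients.

Taking $Q(t)=\prod_{j\neq i}(t-t_j)$ gives $\prod_{j\neq i}|t_i-t_j|\ll\xi$ for each $i$. So each $t_i$ is within $O(\xi^{\frac13})$ of another $t_j$. The four numbers are not all close, so they form two pairs $\{i,j\}$ and $\{k,l\}$ at distance $\gg1$ from each other. The same product bound now gives $|t_i-t_j|\ll\xi$. Taking $Q(t)=(t-t_k)(t-t_l)$ gives $p_i+p_j\ll\xi$. Hence $s_i=-s_j$ and $a_i-a_j\ll\xi$, and then $b_i-b_j\ll\xi$. The other pair is treated in the same way.
\end{proof}

\subsection{Primitive points in a fine lattice}

\begin{lem}\label{lem primitive}
Let $\Omega\subset\R^2$ be a region of area $3$, contained in the disc of radius $C$ around $0$, and bounded by a curve of length at most $C$. Let $\Lambda$ be a lattice of covolume $\Delta$, with successive minima $\nu_1\leq\nu_2$. If $\nu_2$ is small enough in terms of $C$, then $\Omega$ contains at least $1/\Delta$ primitive points of $\Lambda$.
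\end{lem}

\begin{proof}
We have $\Delta\asymp\nu_1\nu_2$, and $\Lambda$ has a fundamental domain of diameter $O(\nu_2)$. So for every integer $1\leq p\leq C/\nu_2$,
\begin{equation*}
\card(p\Lambda\cap\Omega)=\frac3{p^2\Delta}+O_C\!\left(\frac{\nu_2}{p\Delta}\right).
\end{equation*}
A point of $\Omega$ that lies in $p\Lambda$ for some $p>C/\nu_2$ is a multiple of a shortest vector. There are $O_C(1/\nu_1)=O_C(\nu_2/\Delta)$ such points. The sum of $p^{-2}$ over all primes is less than $\frac12$. Hence there are at least $\left(\frac32-O_C(\nu_2\log(2/\nu_2))\right)/\Delta$ primitive points.
\end{proof}

\end{document}
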